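# Critical radii of translation invariant density bases, and a counterexample to the halo conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hagelstein and Parissis proved that a translation invariant basis is a density basis if and only if, for each level $\alpha$, its Tauberian constant is finite after truncation at some radius $r(\alpha)>0$. We determine the possible optimal radii for Busemann–Feller bases: they are exactly the nondecreasing left-continuous functions. This answers both problems in their paper negatively, including a question of de Guzmán. The same construction disproves the halo conjecture for homothecy invariant Busemann–Feller bases in every dimension.

## 1. Introduction

A *Busemann–Feller (BF) basis* in $\mathbb R^d$ is a family $\mathcal B$ of nonempty bounded open sets such that every point lies in members of arbitrarily small diameter. It *differentiates* $f$ if, for almost every $x$, the averages of $f$ over $R\in\mathcal B$ tend to $f(x)$ as $R\ni x$ and $\operatorname{diam}R\to0$. It is a *density basis* if it differentiates the characteristic function of every measurable set. Put
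$$
M_{\mathcal B}f(x)=\sup_{x\in R\in\mathcal B}\frac1{|R|}\int_R|f|,\qquad
C_{\mathcal B}(\alpha)=\sup_{0<|E|<\infty}\frac{|\{M_{\mathcal B}\chi_E>\alpha\}|}{|E|}\quad(0<\alpha<1).
$$
Let $\mathcal B_\rho=\{R\in\mathcal B:\operatorname{diam}R<\rho\}$, and define the *critical radius*
$$
r_{\mathcal B}(\alpha)=\sup\{\rho>0:C_{\mathcal B_\rho}(\alpha)<\infty\},\qquad \sup\emptyset=0 .
$$
The *halo function* is $\varphi_{\mathcal B}(u)=C_{\mathcal B}(1/u)$ for $u>1$, and $\varphi_{\mathcal B}(u)=u$ for $0\le u\le1$. A *homothety* is a map $g(x)=s+tx$ with $t>0$, and we write $|g|=t$.

### Previous results

Busemann and Feller [BF] proved that a homothecy invariant BF basis is a density basis if and only if $C_{\mathcal B}(\alpha)<\infty$ for all $\alpha$. The main theorem of Hagelstein and Parissis [HP] says that a translation invariant basis, even a centered one, is a density basis if and only if $r_{\mathcal B}(\alpha)>0$ for all $\alpha$. (Oniani [O] notes that the BF case had been obtained earlier.) They gave a centered density basis for which no single radius works at all levels. Its BF extension is not a density basis [O], and for BF bases they left two problems open.

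* **Problem 1** (going back to de Guzmán [G]). For a translation invariant BF density basis, must there be $\rho>0$ with $C_{\mathcal B_\rho}(\alpha)<\infty$ for all $\alpha$?
* **Problem 2.** For a translation invariant BF basis, does $C_{\mathcal B}(1/2)<\infty$ imply $C_{\mathcal B}(\alpha)<\infty$ for all $\alpha$?

For homothecy invariant bases of *convex* sets, Hagelstein and Stokolos [HS] proved that finiteness at one level implies finiteness at all levels, and also differentiation of $L^p$ for some $p<\infty$.

The *halo conjecture* asserts that a homothecy invariant BF density basis differentiates every $f$ with $\int\varphi_{\mathcal B}(|f|)<\infty$; see [G, p. 178] and [BH]. Moriyón treated linear halo functions [G, p. 206]. Soria [S] proved that $\varphi_{\mathcal B}(u)\le Cu(1+\log u)^m$ implies differentiation of $L(\log^+L)^m\log^+\log^+L$. The recent survey [H] presents the conjecture as open. I know of no earlier solution of it or of Problems 1 and 2.

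### New results

**Theorem 1.** *Let $d\ge1$. A function $r:(0,1)\to[0,\infty]$ is the critical radius of a translation invariant BF basis in $\mathbb R^d$ if and only if it is nondecreasing and left-continuous. If such an $r$ takes only the values $0$ and $\infty$, the basis can be chosen homothecy invariant.*

Together with [HP], this shows that the critical radii of translation invariant BF density bases are exactly the nondecreasing left-continuous functions $(0,1)\to(0,\infty]$. The choice $r(\alpha)=\alpha$ answers Problem 1 negatively.

For a homothecy invariant basis, $C_{\mathcal B_\rho}=C_{\mathcal B}$ for all $\rho$. Taking $r=0$ on $(0,a]$ and $r=\infty$ on $(a,1)$ therefore gives a basis with $C_{\mathcal B}(\alpha)<\infty$ exactly when $\alpha>a$. So Problem 2 has a negative answer even under homothecy invariance.

**Theorem 2.** *Let $d\ge1$. Let $\Phi:[0,\infty)\to[0,\infty)$ satisfy $\Phi(0)=0$ and $\Phi(1)=1$, and suppose $\Phi(u)/u^p$ is nondecreasing for some $p>1$. There are a homothecy invariant BF density basis $\mathcal B$ in $\mathbb R^d$ and a function $0\le f\in L^1(\mathbb R^d)$ such that*

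1. *$\Phi(u/8)\le\varphi_{\mathcal B}(u)\le C_{p,d}\,\Phi(16u)$ for all $u>1$;*
2. *$\int\Phi(tf)<\infty$, and hence $\int\varphi_{\mathcal B}(tf)<\infty$, for all $t>0$;*
3. *$M_{\mathcal B_\rho}f(x)=\infty$ for all $x\in\mathbb R^d$ and all $\rho>0$.*

*In particular, the halo conjecture is false.*

With $\Phi(u)=u^p$ we get a basis of restricted weak type $(p,p)$ that does not differentiate $L^p$. With $\Phi(u)=u^2e^{u-1}$ we get a homothecy invariant density basis that differentiates no $L^p$ with $p<\infty$. Thus both conclusions of [HS] fail without convexity. We make no claim about the halo conjecture for convex bases, or for nearly linear halo functions such as $u\log^m u$.

### Method and credits

Maximal averages against a singular weight can have restricted weak type $(p,p)$ without weak type $(p,p)$, as for Cesàro averages [JT]. We imitate weighted averages by ordinary averages over random Cantor sets of variable density. The main task is to control the *uncentered* maximal operator of all these sets at once.

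Intersections of affine copies of random Cantor sets were used for centered maximal operators by Łaba and Pramanik [LP]. Lemma 7 adapts the capacity estimate of Lyons [L], using the first-hit argument of [BPP] and the energy comparison of [PP]. Section 6 uses a selection in the style of Córdoba and Fefferman [CF] and an elementary form of the broad–narrow splitting of Bourgain and Guth [BG].

## 2. The main proposition and its consequences

A *template* is a finite partition $\mathcal I$ of $[0,1)$ into intervals $[u,v)$ with rational endpoints, together with masses $m(I)>0$ of sum $1$. Its *floor* is $w=\min_I m(I)/|I|\le1$.

**Proposition 3.** *Let $q\ge2$ be an integer and $q'=q/(q-1)$. Let $(\mathcal I_j,m_j)$, $j\ge1$, be templates with floors $w_j$, and put $\varepsilon_j=1/(j+1)$. There are nonempty open sets $R_j\subset(0,1)$, each a finite union of intervals, with the following properties.*

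**(a)** *We have $|R_j\cap I|\le(1+\varepsilon_j)m_j(I)|R_j|$ for all $I\in\mathcal I_j$. Every $x\in(0,1)$ lies in a translate $R'$ of $R_j$ such that $|R'\cap I|\ge(1-\varepsilon_j)m_j(I)|R'|$ for all $I\in\mathcal I_j$.*

**(b)** *Let $\lambda,\gamma>0$. Let $\mathcal J$ be a set of indices, and for each $j\in\mathcal J$ choose $I_j\in\mathcal I_j$ with $w_j|I_j|\ge\lambda$. For measurable $E\subset\mathbb R$, the union of all homothetic copies $gR_j$, $j\in\mathcal J$, satisfying*
$$|E\cap g(R_j\cap I_j)|>\gamma\,|g(R_j\cap I_j)|$$
*has measure at most $C_q\lambda^{-1}\gamma^{-q'}|E|$.*

Sections 3–6 prove the proposition. We first deduce the theorems.

In $\mathbb R^d$ we use the sets $R_j^{(d)}=R_j\times(0,1)^{d-1}$. Let $M'$ be the uncentered maximal operator over cubes in the last $d-1$ variables, and the identity if $d=1$. One-dimensional maximal operators act in the first variable. We repeatedly use the fact that the measure of a union of open sets is the supremum of the measures of its finite subunions.

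### Proof of Theorem 1

The following lemma uses an enlargement trick from [BH].

**Lemma 4.** *If $C_{\mathcal B}(\alpha)<\infty$, then $C_{\mathcal B}(\alpha')<\infty$ for some $\alpha'<\alpha$.*

*Proof.* Let $C=\max(1,C_{\mathcal B}(\alpha))$ and $\delta=1/(2C)$. Choose $\alpha'\in(0,\alpha)$ with $\alpha'+\delta(1-\alpha')\ge\alpha$.

Take finitely many members of $\mathcal B$ in each of which $E$ has density greater than $\alpha'$, and let $U$ be their union. They cut $U\setminus E$ into finitely many atoms. Let $G$ consist of a fraction $\delta$ of each atom. Then $E\cup G$ has density greater than $\alpha$ in each chosen member. Hence $|U|\le C(|E|+\delta|U|)$, and so $|U|\le2C|E|$. ∎

The function $r_{\mathcal B}$ is clearly nondecreasing. If $0<\rho<r_{\mathcal B}(\alpha)$, Lemma 4 applied to $\mathcal B_\rho$ gives $\alpha'<\alpha$ with $r_{\mathcal B}(\alpha')\ge\rho$. So $r_{\mathcal B}$ is left-continuous.

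Conversely, let $r$ be nondecreasing and left-continuous. Enumerate as $(a_j,k_j)$ all pairs consisting of a rational $a\in(0,1)$ and an integer $k\ge1/a$. The $j$th template gives mass $a_j$ to $[0,1/k_j)$ and mass $1-a_j$ to $I_j=[1/k_j,1)$. Then $w_j\ge1-a_j$ and $|I_j|\ge1/2$.

Apply Proposition 3 with $q=2$. Let $\mathcal B$ consist of all open cubes and, for each $j$, all homothetic copies of $R_j^{(d)}$ of diameter greater than $r(a_j)$. This is a translation invariant BF basis. It is homothecy invariant if $r$ takes only the values $0$ and $\infty$.

*Suppose $0<\rho<r(\alpha)$.* Choose $\alpha'<\alpha$ with $r(\alpha')>\rho$, and put $\gamma=(\alpha-\alpha')/3$. Only indices with $a_j<\alpha'$ contribute to $\mathcal B_\rho$. Let $T$ be the one-dimensional maximal operator over all intervals and all homothetic copies of the $R_j$ with $a_j<\alpha'$.

For such $j$ with $\varepsilon_j\le\gamma$, part (a) gives $|R_j\setminus I_j|\le(\alpha'+\gamma)|R_j|$. Therefore $|E\cap gR_j|>(\alpha-\gamma)|gR_j|$ implies the condition in (b), and we may take $\lambda=(1-\alpha')/2$. The intervals and the finitely many remaining $R_j$ are controlled by a multiple of the Hardy–Littlewood operator. Hence
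$$|\{T\chi_E>\alpha-\gamma\}|\le C|E|$$
with $C$ independent of $E$. This holds in $\mathbb R$, and by Fubini's theorem in $\mathbb R^d$. Since $\chi_E\le1$,
$$\{M_{\mathcal B_\rho}\chi_E>\alpha\}\subset\{M'\chi_{\{T\chi_E>\alpha-\gamma\}}>\gamma\}.$$
The weak type $(1,1)$ of $M'$ now gives $C_{\mathcal B_\rho}(\alpha)<\infty$.

*Suppose $\rho>r(\alpha)$.* Fix $\alpha'<\alpha$ and a rational $a\in(\alpha',\alpha)$. Consider the indices $j$ with $a_j=a$ and $(1-\varepsilon_j)a>\alpha'$. Along them $k_j$ is unbounded. Choose $t_j>0$ so that $t_jR_j^{(d)}$ has diameter in $(r(a),\rho)$, and put
$$E_j=t_j\big((0,1/k_j)\times(0,1)^{d-1}\big).$$
By (a), $M_{\mathcal B_\rho}\chi_{E_j}>\alpha'$ on $t_j(0,1)^d$, a set of measure $k_j|E_j|$. Thus $C_{\mathcal B_\rho}(\alpha')=\infty$ for every $\alpha'<\alpha$. Lemma 4 gives $C_{\mathcal B_\rho}(\alpha)=\infty$.

We conclude that $r_{\mathcal B}=r$. ∎

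### Proof of Theorem 2

The function $\Phi$ is nondecreasing, $\Phi(tu)\le t^p\Phi(u)$ for $0\le t\le1$, and $\Phi(2^i)\ge2^i$ for $i\ge0$. Starting at $0$, place consecutive intervals $A_1,A_2,\dots$ of rational lengths satisfying
$$\frac1{4\Phi(2^i)}\le|A_i|\le\frac1{2\Phi(2^i)} .$$
Their total length is at most $1/2$.

The $j$th template gives mass $2^{-i-1}$ to $A_i$ for $1\le i\le j$. It gives the remaining mass to the remaining interval, which we call $A_0$ (it depends on $j$). Then $w_j\ge1/2$, and
$$w_j|A_i|\ge\frac1{8\Phi(2^i)}\qquad(0\le i\le j).$$
Choose $s>1$ and an integer $q\ge2$ with $sq'<p$. Apply Proposition 3, and let $\mathcal B$ consist of all homothetic copies of all the $R_j^{(d)}$. Let $T$ be the maximal operator of this basis for $d=1$.

*Upper bound.* Given $\alpha\in(0,1)$, choose $k$ with $4/\alpha\le2^k<8/\alpha$. Suppose $|E\cap gR_j|>\alpha|gR_j|$, and let $\gamma_i$ be the density of $E$ in $g(R_j\cap A_i)$. By (a), $|R_j\cap A_i|\le2^{1-i}|R_j|$. The indices $i>k$ therefore contribute at most $2^{1-k}\le\alpha/2$ to the density of $E$ in $gR_j$. It follows that
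$$\sum_{0\le i\le\min(j,k)}2^{k-i}\gamma_i>1 .$$
Hence $\gamma_i>(1-2^{1-s})2^{-s(k-i)}$ for some $i\le\min(j,k)$. Applying (b) for each $i$ separately gives
$$
|\{T\chi_E>\alpha\}|\le C\sum_{i=0}^k\Phi(2^i)2^{sq'(k-i)}|E|
\le C\Phi(2^k)\sum_{i=0}^k2^{-(p-sq')(k-i)}|E|\le C\Phi(8/\alpha)|E| .
$$
In $\mathbb R^d$ we have $M_{\mathcal B}\chi_E\le M'(T\chi_E)$. The standard inequality $|\{M'h>\alpha\}|\le C\alpha^{-1}\int_{\{h>\alpha/2\}}h$ for $h\ge0$ yields
$$
|\{M_{\mathcal B}\chi_E>\alpha\}|\le C\sum_{k\ge0}2^k|\{T\chi_E>2^{k-1}\alpha\}|
\le C\Phi(16/\alpha)\sum_{k\ge0}2^{k(1-p)}|E| .
$$
This is the upper bound in assertion 1. By [BF], $\mathcal B$ is a density basis.

*Lower bound.* Let $E_i=A_i\times(0,1)^{d-1}$ for $i\ge1$. By (a), $M_{\mathcal B}\chi_{E_i}\ge2^{-i-2}$ on $(0,1)^d$. So for $2^{i+2}<u\le2^{i+3}$ we have $\varphi_{\mathcal B}(u)\ge1/|A_i|\ge\Phi(u/8)$. For $1<u\le8$ use $\varphi_{\mathcal B}(u)\ge1$.

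*The function $f$.* Put
$$f_0=\sum_{i\ge1}\frac{2^i}{i}\chi_{E_i}.$$
Then $f_0\in L^1$, since $|E_i|\le2^{-ip}$. Also $\int\Phi(tf_0)<\infty$ for all $t>0$, because $\Phi(t2^i/i)|E_i|\le(t/i)^p$ for $i\ge t$. By (a), every point of $(0,1)^d$ lies in a translate of $R_j^{(d)}$ over which $f_0$ has average at least $\frac14\sum_{i\le j}1/i$. This tends to infinity with $j$.

Enumerate the open cubes with rational vertices as $g_\nu(0,1)^d$, $\nu\ge1$, and put $f_\nu=f_0\circ g_\nu^{-1}$. Choose $c_\nu>0$ so small that $c_\nu\|f_\nu\|_1\le2^{-\nu}$ and $\int\Phi(4^\nu c_\nu f_\nu)\le2^{-\nu}$. Then $f=\sum_{\nu\ge1}c_\nu f_\nu$ is integrable and satisfies assertion 3.

Wherever $f$ is finite, $f\le2^\nu c_\nu f_\nu$ for some $\nu$. Hence
$$\int\Phi(tf)\le\sum_\nu\int\Phi(t2^\nu c_\nu f_\nu)<\infty .$$
Since $\varphi_{\mathcal B}(u)\le u+C\Phi(16u)$, assertion 2 follows. ∎

**Remark.** For $d=1$, Theorem 2 cannot be extended to $p=1$ (compare [G, p. 206]). Suppose $\mathcal B$ is homothecy invariant and $\varphi_{\mathcal B}(u)\le Cu$. Take $R\in\mathcal B$ and $x,y\in R$ with $y-x>\frac12\operatorname{diam}R$. For small $\delta$, the sets $t(R-x)$ with $\frac12\le t\le1$ all contain $E=(-\delta,\delta)$. Their union contains the points $t(y-x)$, so it has measure at least $\frac14\operatorname{diam}R$. Testing at level $\delta/|R|$ gives $\operatorname{diam}R\le8C|R|$. Thus $\mathcal B$ differentiates $L^1$.

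## 3. Random Cantor sets

From now on, $C$ denotes constants depending at most on $q$. For an interval $V$, we write $tV$ for its concentric dilate.

Fix an integer $b\ge3$. Put $\theta=1-1/b$, and define $\beta\in(0,1)$ by $b^{-\beta}=\theta$. Note that $\beta\to0$ as $b\to\infty$.

A *cell of generation $k\ge0$* is an interval $[ib^{-k},(i+1)b^{-k})$ with $i\in\mathbb Z$. Independently for every cell, choose one of its $b$ children uniformly at random. Let $Z_0=\mathbb R$, and obtain $Z_{k+1}$ from $Z_k$ by deleting the chosen children of the cells of generation $k$. In every realization, $Z_n$ has density $\theta^{n-k}$ in each cell of generation $k\le n$ contained in $Z_k$.

Define
$$D_n(\ell)=\min\{1,\ \theta^n\max(1,\ell^{-\beta})\},\qquad D_n(0)=1 .$$
This function is nonincreasing. It equals $1$ for $\ell\le b^{-n}$ and $\theta^n$ for $\ell\ge1$, and $D_n(b^{-k})=\theta^{n-k}$ for $0\le k\le n$. Moreover,
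$$
D_n(\ell)\le(\ell'/\ell)^\beta D_n(\ell')\quad(0<\ell\le\ell'),\qquad D_k\le\theta^{k-n}D_n\quad(k\le n).\tag{1}
$$

**Lemma 5.** *Let $I$ be an interval $[u,v)$ with integer endpoints, and let $J=Z_n\cap I$ in any realization. If $V$ is an interval of length $\ell>0$, then $|J\cap V|\le5\ell D_n(\ell)$. If also $\ell\le|I|$ and $V$ meets $J$, then $|J\cap3V|\ge\frac14\ell D_n(\ell)$.*

*Proof.* Both claims are clear for $\ell\le b^{-n}$. Otherwise let $k\ge0$ be least with $b^{-k}\le\ell$. Then $k\le n$ and $D_n(\ell)\le\theta^{n-k}\le\frac32D_n(\ell)$. The cells of generation $k$ meeting $V$ have total length at most $3\ell$, which gives the upper bound.

For the lower bound, take $x\in V\cap J$. Let $W$ be the cell of generation $k-1$ containing $x$ if $k\ge1$, and let $W=I$ if $k=0$. In $W$ choose $\nu=\lfloor\ell b^k\rfloor$ consecutive cells of generation $k$, one of which contains $x$. They lie in $3V$. At least $\max(1,\nu-1)\ge\ell b^k/4$ of them are contained in $Z_k$, and $J$ has density $\theta^{n-k}$ in each of those. ∎

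**Lemma 6.** *For all $x_1,\dots,x_q\in\mathbb R$,*
$$\mathbb P(x_1,\dots,x_q\in Z_n)\le\theta^n\prod_{i=2}^q\max_{l<i}D_n(|x_i-x_l|).$$

*Proof.* The probability equals $\prod_v(1-c_v/b)$. Here $v$ runs over the cells of generation less than $n$, and $c_v$ counts the children of $v$ containing some $x_i$. Since $1-c/b\le\theta^c$, the probability is at most $\theta^N$, where $N$ counts the cells of generations $1,\dots,n$ containing some $x_i$.

The point $x_1$ contributes $n$ cells. For $i\ge2$, the point $x_i$ contributes $n-k$ new cells, where $k\le n$ is the last generation in which it shares a cell with an earlier point ($k=0$ if there is none). Finally, $\theta^{n-k}\le\max_{l<i}D_n(|x_i-x_l|)$. ∎

**Lemma 7.** *Let $A\subset\mathbb R$ be finite, let $y_1,\dots,y_N\in\mathbb R$, and let $t>0$. Suppose $\sum_lD_n(|x-y_l|)\ge t$ for every $x\in A$. Then, for $0\le k\le n$,*
$$\mathbb P(Z_k\cap A\ne\emptyset)\le144\,\theta^kN/t .$$

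*Proof.* Given $Z_k$, each of its points lies in $Z_n$ with probability $\theta^{n-k}$. So it suffices to treat $k=n$.

For $x\in A$, let $T_x$ be the event that $x$ is the leftmost point of $A\cap Z_n$, and put $\sigma(x)=\mathbb P(T_x)$. We must bound $\sigma(A)$, and we may assume it is positive. Let $x\wedge y$ be the last generation $\le n$ in which $x$ and $y$ share a cell, or $0$ if there is none. We claim that
$$\mathbb P(y\in Z_n\mid T_x)\ge\tfrac12\theta^{\,n-x\wedge y}\qquad(x\le y,\ \sigma(x)>0).\tag{2}$$

This is trivial if $x,y$ share a cell of generation $n$. It follows from independence if they lie in different unit cells. Otherwise let $v$ be their smallest common cell, and let $v'$ be its child containing $y$. Since $v'$ lies to the right of $x$, the event $T_x$ does not depend on the choices at $v'$ and its descendants.

Fix all choices except the one at $v$. If deleting $v'$ makes $T_x$ occur, then so does deleting any of the $b-1$ children of $v$ not containing $x$. Hence, given $T_x$, the cell $v'$ is deleted with probability at most $1/(b-1)\le1/2$. If it is not deleted, $y$ survives with probability $\theta^{n-x\wedge y-1}$. This proves (2).

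Since $\mathbb P(y\in Z_n)=\theta^n$, (2) gives $\sum_{x\le y}\sigma(x)\theta^{-x\wedge y}\le2$. By symmetry,
$$\sum_{x,y}\sigma(x)\sigma(y)\theta^{-x\wedge y}\le4\sigma(A).$$
Put $\kappa=\theta^{-n}D_n$ and $a_i=\theta^{-i}-\theta^{-i+1}$. Then
$$
\theta^{-x\wedge y}=1+\sum_{i=1}^na_i\mathbf 1[x\wedge y\ge i],\qquad
\kappa(s)\le\tfrac32\Big(1+\sum_{i=1}^na_i\mathbf 1[s\le b^{-i}]\Big).
$$
Points at distance at most $b^{-i}$ lie in equal or adjacent cells of generation $i$. By Cauchy–Schwarz,
$$(\sigma\times\sigma)\{|x-y|\le b^{-i}\}\le3(\sigma\times\sigma)\{x\wedge y\ge i\}.$$
Consequently $\sum_{x,y}\sigma(x)\sigma(y)\kappa(|x-y|)\le18\sigma(A)$. The set
$$A'=\Big\{z\in A:\sum_{x\in A}\sigma(x)\kappa(|x-z|)\le36\Big\}$$
therefore satisfies $\sigma(A')\ge\sigma(A)/2$.

Given $y\in\mathbb R$, let $z$ be a point of $A'$ nearest to $y$. For $x\in A'$ we have $|x-z|\le2|x-y|$, so $\kappa(|x-y|)\le2\kappa(|x-z|)$ by (1). Thus $\sum_{x\in A'}\sigma(x)\kappa(|x-y|)\le72$ for every $y$. Finally,
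$$\tfrac12t\sigma(A)\le\sum_l\sum_{x\in A'}\sigma(x)D_n(|x-y_l|)\le72\,\theta^nN.\qquad∎$$

## 4. Construction of the sets $R_j$

We treat $j=1,2,\dots$ in turn and suppress the current index $j$. Choose $b\ge3$ so large that
$$
b\ge b_i^{n_i}\ \ (i<j),\qquad \theta\ge1-\varepsilon/2,\qquad q\beta\le\tfrac12,\qquad(5/|I|)^\beta\le2\ \ (I\in\mathcal I).\tag{3}
$$
Let $v(I)=m(I)/|I|$ and $v_*=\max_Iv(I)$. Define integers $n(I)\ge0$ by
$$\theta\, v(I)/v_*<\theta^{n(I)}\le v(I)/v_* .$$
Put $n=\max_In(I)$ and $\eta=\theta^{qn}\min_I|I|$. Fix an integer $H\ge1$ with $2^H\ge b^n$.

Let $L$ be a large integer such that each interval $\hat I=\{Lx:x\in I\}$ has integer endpoints and
$$|\hat I|\ge\max(2^{H+2},\,2/\varepsilon).\tag{4}$$
For a realization $\omega$, put
$$J_I^\omega=Z_{n(I)}\cap\hat I,\qquad S^\omega=\bigcup_{I\in\mathcal I}J_I^\omega .$$
In every realization,
$$
|J_I^\omega|=\theta^{n(I)}L|I|,\qquad
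\theta\, m(I)\le\frac{|J_I^\omega|}{|S^\omega|}\le\frac{m(I)}\theta,\qquad
\theta^nL\le|S^\omega|\le\frac{2\theta^nL}{w}.\tag{5}
$$
For homotheties $g,h$ of $\mathbb R$, define
$$
\|g-h\|=\sup_{0\le x\le L}|gx-hx|,\qquad
\Delta(g,h)=\frac{\|g-h\|}{|h|}=\sup_{0\le x\le L}|h^{-1}gx-x| .
$$
The quantity $\Delta$ is unchanged when $g$ and $h$ are composed on the left with the same homothety.

**Lemma 8.** *If $L$ is large enough, there is a realization, whose sets we denote by $J_I$ and $S$, with the following two properties.*

(i) *Whenever $I\in\mathcal I$ and $|g_1|\le|g_i|\le2^H|g_1|$ for $1\le i\le q$,*
$$\Big|\bigcap_ig_iJ_I\Big|\le\mathbb E\Big|\bigcap_ig_iJ_I^\omega\Big|+\eta L|g_1| .$$

(ii) *For every finite set $\Gamma$ of homotheties $g$ with $\|g-\mathrm{id}\|\le1$,*
$$\Big|\bigcup_{g\in\Gamma}gS\Big|\le\mathbb E\Big|\bigcup_{g\in\Gamma}gS^\omega\Big|+\eta L .$$

*Proof.* In this proof, constants may depend on all parameters except $L$. In (i) we may assume that $g_1=\mathrm{id}$ and that each $g_i[0,L]$ meets $[0,L]$.

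Each measure $X$ under consideration is a function of $L$ independent variables, namely the collections of choices within the unit cells of $[0,L)$. Changing one variable changes $X$ by at most $c=3q2^H$. McDiarmid's bounded differences inequality [M] states that in this situation
$$\mathbb P(X>\mathbb EX+s)\le\exp\big(-2s^2/(c^2L)\big).$$
For $s=\eta L/3$ this is exponentially small in $L$. So it suffices to find polynomially many of these random variables that approximate all the others within $\eta L/3$, uniformly in $\omega$. Let $\zeta>0$ be small and independent of $L$.

In (i), $J_I^\omega$ has at most $Lb^n$ components. Moving each $g_i$ by at most $\zeta$ in the norm $\|\cdot\|$ changes $X$ by at most $2q\zeta Lb^n$. The coordinates $g_i(0),g_i(L)$ are $O(L)$, so a net of $O(L^{2q})$ tuples suffices.

In (ii), the set $\{\|g-\mathrm{id}\|\le1\}$ has a $\zeta$-net whose size is independent of $L$. Each nonempty $\Gamma$ is within Hausdorff distance $\zeta$ of a subset of this net. Each of the two corresponding unions lies in the closed $\zeta$-neighborhood of the other. Each is a union of intervals of length at least $b^{-n}/2$ inside $[-1,L+1]$, so it has at most $2b^n(L+2)$ components. Their measures therefore differ by at most $4\zeta b^n(L+2)$.

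Taking $\zeta$ small enough completes the proof. ∎

Fix such an $L$ and such a realization, and define
$$R_j=\{x/L:\ x\in\operatorname{int}S\}.$$

**Proof of Proposition 3(a).** The upper bound follows from (3) and (5). Every unit cell of $[0,L)$ meets $\operatorname{int}S$. So every point of $(0,L)$ lies in $s+\operatorname{int}S$ for some $|s|<1$. This translation moves at most one unit cell of $\hat I$ out of $\hat I$. By (3)–(5),
$$|(s+S)\cap\hat I|\ge(1-1/|\hat I|)\,|J_I|\ge(1-\varepsilon)m(I)|S|.\qquad∎$$

The next estimate is what controls the uncentered operator.

**Lemma 9.** *Let $\Gamma$ and $\mathcal G$ be finite sets of homotheties, and let $0<t\le1$. Suppose that*
$$\sum_{h\in\mathcal G:\ \Delta(g,h)\le1}D_n(\Delta(g,h))\ge t\qquad\text{for every }g\in\Gamma .$$
*Then $\big|\bigcup_{g\in\Gamma}gS\big|\le Ct^{-1}\sum_{h\in\mathcal G}|hS|$.*

*Proof.* Partition $\Gamma$ into classes according to the three integers
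$$e=\lfloor\log_2|g|\rfloor,\qquad\lfloor2^{-e}g(0)\rfloor,\qquad\lfloor2^{-e}g(L)\rfloor .$$
Call $h\in\mathcal G$ *adjacent* to a class if $\Delta(g,h)\le1$ for some $g$ in that class. In that case $\|g-h\|\le|h|$ and $\big||g|-|h|\big|\le2|h|/L\le|h|/4$. So each $h$ is adjacent to at most $C$ classes, and $|h|$ is comparable to $|g|$ throughout those classes.

It therefore suffices to treat one class $\Gamma'$, with a member $g_0$ and adjacent elements $h_1,\dots,h_N$, and to prove
$$\Big|\bigcup_{g\in\Gamma'}gS\Big|\le CN|g_0S|/t .$$
Composing on the left with $g_0^{-1}$, we may assume that $g_0=\mathrm{id}$ and that $\|g-\mathrm{id}\|\le1$ on $\Gamma'$.

Fix $y\in\mathbb R$ and $I\in\mathcal I$, and let $A=\{g^{-1}y:g\in\Gamma'\}\cap\hat I$. This set is empty unless $\operatorname{dist}(y,\hat I)\le1$. For $x=g^{-1}y\in A$ we have
$$|x-h_l^{-1}y|=|x-h_l^{-1}gx|\le\Delta(g,h_l).$$
Hence $\sum_lD_n(|x-h_l^{-1}y|)\ge t$. By Lemma 7,
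$$\mathbb P\Big(y\in\bigcup_{g\in\Gamma'}gJ_I^\omega\Big)\le144\,\theta^{n(I)}N/t .$$
Integrating in $y$ and summing over $I$ gives $\mathbb E|\bigcup_{g\in\Gamma'}gS^\omega|\le432N|S|/t$. Now apply Lemma 8(ii), noting that $\eta L\le|S|\le N|S|/t$. ∎

## 5. Intersections

Fix $\lambda$, $\mathcal J$ and the intervals $I_j$ of Proposition 3(b). We restore the index $j$, and write $k_j=n_j(I_j)$ and $J_j=J_{I_j}$.

A *piece of type $j$* is a pair $(j,g)$ with $j\in\mathcal J$ and $g$ a homothety. We identify it with the set $P=gJ_j$ and attach to it
$$
V_P=g\hat I_j,\qquad P^*=gS_j,\qquad D_P(\ell)=D_{k_j}(\ell/|g|),
$$
$$
e(P)=\lfloor\log_2|g|\rfloor,\qquad B(P)=\lfloor e(P)/H_j\rfloor .
$$
Here $D_{k_j}$, and $\Delta$ below, are formed with the parameters of type $j$.

For pieces $P=(j,g)$ and $P'=(j',g')$, let $K=K_1+K_2$, where
$$
K_1(P,P')=\frac{|P'\cap3V_P|}{|V_P|},\qquad
K_2(P,P')=\begin{cases}D_{k_j}(\Delta(g,g'))&\text{if }j=j'\text{ and }\Delta(g,g')\le1,\\0&\text{otherwise.}\end{cases}
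$$
Note that $1\le K(P,P)\le2$.

Suppose $P\cap P'\neq\emptyset$ and $|V_P|\le|V_{P'}|$. Lemma 5 gives
$$D_{P'}(|V_P|)\le4K_1(P,P').\tag{6}$$
If in addition $j=j'$, then
$$D_{k_j}(\Delta(g,g'))\le4K(P,P').\tag{7}$$
Indeed, this is trivial when $\Delta(g,g')\le1$. Otherwise the left side equals $\theta_j^{k_j}\le D_{P'}(|V_P|)$, and (6) applies.

**Lemma 10.** *Let $P_i=(j_i,g_i)$, $1\le i\le q$, be pieces, not necessarily distinct, with $|V_{P_1}|\le\dots\le|V_{P_q}|$. Suppose all $e(P_i)$ have the same parity and all $B(P_i)$ have the same parity. Assume one of the following:*

(A) *the pairs $(j_i,B(P_i))$ are pairwise distinct;*

(B) *these pairs are all equal, and the $e(P_i)$ are either all equal or pairwise distinct.*

*Then*
$$|P_1\cap\dots\cap P_q|\le C|P_1|\prod_{i=2}^q\sum_{l<i}K(P_l,P_i).$$

*Proof.* Put $V=V_{P_1}$ and $X=\bigcap_iP_i\subset V$. We may assume $X\ne\emptyset$.

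*Case (A).* Call $[b_j^{-n_j}|g|,\,|g|]$ the *range* of the piece $P=(j,g)$. The function $D_P$ equals $1$ below the range and is constant above it.

If two of our pieces have the same type $j$, their values of $B$ differ by at least $2$. Their dilation factors then differ by a factor greater than $2^{H_j}\ge b_j^{n_j}$, so their ranges are disjoint.

Let $|V|=\ell_0>\ell_1>\dots>\ell_m$ list $|V|$ together with all endpoints of ranges that are smaller than $|V|$. Then $m\le2q$, and $D_{P_i}(\ell_m)=1$ for all $i$. Put
$$\tau_{i,s}=D_{P_i}(\ell_s)/D_{P_i}(\ell_{s+1})\le1 .$$

Fix $s$. We have $\tau_{i,s}=1$ unless the range of $P_i$ contains $[\ell_{s+1},\ell_s]$. The pieces whose ranges contain this interval have distinct types. If $j$ is the smallest of these types and $j'$ is another, then $\ell_s/\ell_{s+1}\le b_j^{n_j}\le b_{j'}$ by (3). By (1), the piece of type $j'$ has $\tau_{i,s}\ge\theta_{j'}\ge1/2$. Thus $\tau_{i,s}\ge1/2$ for all but at most one $i$, and
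$$\min_i\tau_{i,s}\le2^q\prod_i\tau_{i,s}.\tag{8}$$

Let $N_s$ be the least number of intervals of length $\ell_s$ covering $X$, so $N_0=1$. Let $W$ be an interval of length $\ell_s$, and fix $i$. Consider the intervals $U$ of a grid of mesh $\ell_{s+1}$ that meet $W\cap P_i$. Their triples lie in $5W$ and have bounded overlap. By Lemma 5,
$$|P_i\cap3U|\ge\tfrac14\ell_{s+1}D_{P_i}(\ell_{s+1}),\qquad|P_i\cap5W|\le25\,\ell_sD_{P_i}(\ell_s).$$
So there are at most $C\tau_{i,s}\ell_s/\ell_{s+1}$ such intervals $U$. Consequently
$$N_{s+1}\ell_{s+1}\le CN_s\ell_s\min_i\tau_{i,s}.$$
Iterating and using (8), we obtain
$$|X|\le N_m\ell_m\le C|V|\prod_{i=1}^qD_{P_i}(|V|).$$
Now $|V|D_{P_1}(|V|)=|P_1|$, and (6) bounds the remaining factors by $4K_1(P_1,P_i)$.

*Case (B).* Drop the common index $j$. We have $|g_1|\le\dots\le|g_q|\le2^H|g_1|$. For $l<i$, let $u_{li}(y)=g_i^{-1}y-g_l^{-1}y$. Lemma 6 gives
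$$
\mathbb E\Big|\bigcap_ig_iJ_I^\omega\Big|\le\frac{|P_1|}{|V|}\int_V\prod_{i=2}^q\sum_{l<i}D_k(|u_{li}(y)|)\,dy.\tag{9}
$$
We claim that
$$\Big(\frac1{|V|}\int_VD_k(|u_{li}|)^q\Big)^{1/q}\le C\,D_k(\Delta(g_l,g_i)).\tag{10}$$

Write $u=u_{li}$ and $s=\sup_V|u|$. If $s=0$, then $g_l=g_i$ and (10) is trivial. Otherwise, since $u$ is affine,
$$|\{y\in V:|u(y)|\le\delta s\}|\le4\delta|V|\qquad(\delta>0).$$
By (1) and (3), $D_k(|u|)^q\le(s/|u|)^{1/2}D_k(s)^q$ on $V$. So the left side of (10) is at most $CD_k(s)$. It remains to compare $D_k(s)$ with $D_k(\Delta(g_l,g_i))$.

* Suppose the $e(P_i)$ are all equal. The interval $g_l[0,L]$ meets $V$ and has length at most $2|V|/|I|$, so it lies in $(5/|I|)V$. Hence $\Delta(g_l,g_i)=\sup_{g_l[0,L]}|u|\le5s/|I|$. By (1) and (3), $D_k(s)\le2D_k(\Delta(g_l,g_i))$.
* Suppose the $e(P_i)$ are distinct. By parity, $|g_i|\ge2|g_l|$. The slope of $u$ then has modulus at least $1/(2|g_l|)\ge2^{-H-1}/|g_1|$. By (4), $s\ge2^{-H-2}|\hat I|\ge1$. So $D_k(s)=\theta^k\le D_k(\Delta(g_l,g_i))$.

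This proves (10). By Hölder's inequality, the right side of (9) is at most
$$C|P_1|\prod_{i=2}^q\sum_{l<i}D_k(\Delta(g_l,g_i)).$$
The error in Lemma 8(i) satisfies $\eta L|g_1|\le\theta^{(q-1)k}|P_1|$. It obeys the same bound, since $D_k\ge\theta^k$. An application of (7) finishes the proof. ∎

## 6. Proof of Proposition 3(b)

Every homothetic copy of $R_j$ is the interior of $P^*$ for a piece $P$. The corresponding copy of $R_j\cap I_j$ differs from $P$ by a finite set. So it suffices to bound $|\bigcup_{P\in\mathcal P}P^*|$ for a finite family $\mathcal P$ of pieces satisfying $|E\cap P|>\gamma|P|$.

List $\mathcal P$ in order of nonincreasing $|V_P|$. Going down the list, select $P$ if
$$\sum_{P'\text{ already selected}}K(P,P')\le1 .$$
Let $\mathcal S$ be the selected family, and put $F=\sum_{P\in\mathcal S}\chi_P$. Since $1\le K(P,P)\le2$, we have
$$\sum_{P'\in\mathcal S}K(P,P')\ge1\quad(P\in\mathcal P),\tag{11}$$
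$$\sum_{P'\in\mathcal S\text{ not later than }P}K(P,P')\le3\quad(P\in\mathcal S).\tag{12}$$

**Step 1: the union.** We show that
$$\Big|\bigcup_{P\in\mathcal P}P^*\Big|\le C\lambda^{-1}\|F\|_1.\tag{13}$$
By (11), each $P\in\mathcal P$ satisfies $\sum_{P'\in\mathcal S}K_1(P,P')\ge\frac12$ or $\sum_{P'\in\mathcal S}K_2(P,P')\ge\frac12$.

In the first case let $W=(3/\lambda)V_P$. Since $\lambda\le|I_j|\le1$, this interval contains both $3V_P$ and $P^*$. The average of $F$ over $W$ is at least $\lambda/6$. By the Hardy–Littlewood inequality, the union of these $P^*$ has measure at most $C\lambda^{-1}\|F\|_1$.

In the second case treat each type $j$ separately. Let $\Gamma$ consist of the homotheties of these pieces of type $j$, and let $\mathcal G$ consist of those of the selected pieces of type $j$. By the second inequality in (1), Lemma 9 applies with $t=\frac12\theta_j^{n_j-k_j}$. By (5),
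$$\theta_j^{k_j-n_j}|S_j|\le\frac{2|J_j|}{w_j|I_j|}\le\frac{2|J_j|}\lambda .$$
So the union of these $P^*$ has measure at most $C\lambda^{-1}\sum_{h\in\mathcal G}|hJ_j|$. Summing over $j$ proves (13).

**Step 2: the overlap.** We show that
$$\|F\|_q^q\le C\|F\|_1.\tag{14}$$
Split $\mathcal S$ into four subfamilies according to the parities of $e$ and $B$. Property (12) passes to subfamilies, so we may assume both parities are constant.

For finitely many numbers $x_a\ge0$ with sum $\Sigma$,
$$\Sigma^q\le(2q)^q\sum_ax_a^q+2^q\sum_{a_1,\dots,a_q\text{ distinct}}x_{a_1}\cdots x_{a_q}.\tag{15}$$
Indeed, either some $x_a\ge\Sigma/(2q)$, or summing one index at a time shows that the last sum is at least $(\Sigma/2)^q$.

Apply (15) pointwise to $F$, grouping the pieces by $(j,B)$. Then apply it within each group, grouping by $e$. This bounds $\|F\|_q^q$ by $C\sum|P_1\cap\dots\cap P_q|$, where the sum is over tuples of selected pieces satisfying (A) or (B) of Lemma 10.

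These conditions are symmetric in the pieces. At the cost of a factor $q!$, we may therefore keep only the tuples in which $P_i$ is not later than $P_l$ whenever $l<i$. For such tuples $|V_{P_1}|\le\dots\le|V_{P_q}|$, and Lemma 10 gives
$$\|F\|_q^q\le C\sum_{P_1,\dots,P_q}|P_1|\prod_{i=2}^q\sum_{l<i}K(P_l,P_i).$$
Sum successively over $P_q,P_{q-1},\dots,P_2$. By (12), the sum over $P_i$ contributes a factor of at most $3(i-1)$. What remains is $C\sum_{P_1\in\mathcal S}|P_1|$, which proves (14).

**Step 3: conclusion.** By Hölder's inequality and (14),
$$\gamma\|F\|_1\le\int_EF\le|E|^{1/q'}\|F\|_q\le C|E|^{1/q'}\|F\|_1^{1/q}.$$
Hence $\|F\|_1\le C\gamma^{-q'}|E|$. Together with (13), this proves Proposition 3(b), and completes the proofs of Theorems 1 and 2. ∎

## References

[BPP] I. Benjamini, R. Pemantle, Y. Peres, *Martin capacity for Markov chains*, Ann. Probab. 23 (1995).

[BH] O. Beznosova, P. Hagelstein, *Continuity of halo functions associated to homothecy invariant density bases*, Colloq. Math. 134 (2014), 235–243.

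[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BF] H. Busemann, W. Feller, *Zur Differentiation der Lebesgueschen Integrale*, Fund. Math. 22 (1934), 226–256.

[CF] A. Córdoba, R. Fefferman, *A geometric proof of the strong maximal theorem*, Ann. of Math. 102 (1975).

[G] M. de Guzmán, *Differentiation of Integrals in $\mathbb R^n$*, Lecture Notes in Math. 481, Springer, 1975.

[H] P. Hagelstein, *Current perspectives on the Halo Conjecture*, Adv. Nonlinear Stud. (2025), doi:10.1515/ans-2023-0157.

[HP] P. Hagelstein, I. Parissis, *Tauberian constants associated to centered translation invariant density bases*, Fund. Math. 243 (2018), 169–177; arXiv:1705.10094.

[HS] P. Hagelstein, A. Stokolos, *Tauberian conditions for geometric maximal operators*, Trans. Amer. Math. Soc. 361 (2009).

[JT] W. Jurkat, J. Troutman, *Maximal inequalities related to generalized a.e. continuity*, Trans. Amer. Math. Soc. 252 (1979).

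[LP] I. Łaba, M. Pramanik, *Maximal operators and differentiation theorems for sparse sets*, Duke Math. J. 158 (2011).

[L] R. Lyons, *Random walks, capacity and percolation on trees*, Ann. Probab. 20 (1992).

[M] C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics 1989, Cambridge University Press.

[O] G. Oniani, *On the differentiation of integrals with respect to translation invariant convex density bases*, Fund. Math. 246 (2019), 205–216.

[PP] R. Pemantle, Y. Peres, *Galton–Watson trees with the same mean have the same polar sets*, Ann. Probab. 23 (1995).

[S] F. Soria, *Note on differentiation of integrals and the halo conjecture*, Studia Math. 81 (1985).
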